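\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\title{Compact quotients of rank one groups and maximal immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Alessandrini and Li related three objects: strictly dominated surface group representations, AdS $3$-manifolds fibered by geodesics, and equivariant minimal surfaces in the space of geodesics. We extend this correspondence to compact quotients of $SO_0(n,1)$ for every $n$. More generally, we construct equivariant maximal graphs over any closed manifold of curvature $\geq -1$, with values in any Hadamard manifold of curvature $\leq -1$.

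We also show that the correspondence fails for $SU(2,1)$ and $SU(3,1)$: these groups have compact quotients that are not fibered by translates of a maximal compact subgroup. This disproves Tholozan's geometric fibration conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Anti-de Sitter $3$-space is locally the group $SO_0(2,1)$, and its isometries are, up to finite index, the left and right multiplications. Closed AdS $3$-manifolds are thus the first case of a more general object: compact quotients of a rank one Lie group $G$ by discrete subgroups of $G\times G$. Such a quotient is described by a cocompact lattice $\Gamma<G$ and a representation $\rho:\Gamma\to G$. One says that $\rho$ is strictly dominated if the symmetric space $X$ of $G$ has a $\rho$-equivariant self-map with Lipschitz constant less than $1$.

In the AdS case, Alessandrini and Li \cite{AL} use Higgs bundles to build, from a reductive strictly dominated representation, an AdS structure on a circle bundle whose fibers are time-like geodesics. This recovers results of Salein \cite{Sal} and Gu\'eritaud--Kassel \cite{GK}. They go on to show that the fibers can be chosen to form a minimal surface in the Klein quadric, and that the existence of such a surface characterizes domination \cite[Theorems 6.2 and 6.3]{AL}. The conformal structure of this surface comes from a theorem of Tholozan \cite{T1}, which builds on \cite{DT} and allows any target of curvature $\leq-1$. Sagman \cite{Sag} expressed that theorem in terms of maximal surfaces in a pseudo-Riemannian product and extended it to punctured surfaces. These arguments depend on Hopf differentials and Teichm\"uller space, so they apply only to surfaces.

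Our first result removes the restriction on the dimension. Let $M$ be any closed Riemannian manifold of curvature $\geq-1$, and let $\rho$ be an isometric action of $\pi_1(M)$ on a Hadamard manifold $Y$ of curvature $\leq-1$. We prove that \emph{the pseudo-Riemannian product $\widetilde M\times Y$ contains an invariant spacelike maximal graph if and only if $\rho$ is reductive and strictly dominated}. The graph can be chosen to maximize the volume. See Theorem \ref{thm:main}. For $M$ hyperbolic and $Y=\HH^n$, this gives the theorem of Alessandrini and Li for $SO_0(n,1)$ and every $n$, see Theorem \ref{thm:SO}. The curvature bound on $Y$ is sharp, see section \ref{sec:reflection}.

The graph is found by mean curvature flow. The closest earlier result is due to Li and Salavessa \cite{LS}, who treat this flow when $M$ has non-negative Ricci curvature. In their setting the slope of the graph is controlled directly by the maximum principle, and the limits are totally geodesic. In negative curvature the relevant term has the wrong sign. For hypersurfaces, such terms are classically absorbed with an auxiliary function, as in Bartnik \cite{Ba} and Gerhardt \cite{Ge}. In section \ref{sec:estimate} we show that domination supplies a function of two points which does this in any codimension.

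Our second result concerns the fibration itself. Gu\'eritaud and Kassel \cite{GK} proved that compact quotients of $SO_0(n,1)$ are fibered by translates of $SO(n)$. This led Tholozan \cite[\S 8]{T2} to the \emph{geometric fibration conjecture}: every compact quotient of a reductive homogeneous space by a torsion-free group should be fibered, over a closed aspherical manifold, by translates of the maximal compact subspace. The conjecture also holds for standard quotients and for $SO(2n,2)/U(n,1)$ \cite{MST,KT}, and it motivated the recent work \cite{KMT}, to which we refer for its status. We prove that \emph{the conjecture is false for the group manifolds $SU(2,1)$ and $SU(3,1)$}, see Theorem \ref{thm:SU}. Our examples are deformations of standard quotients, and they fill an open set of representations.

The examples combine three known ideas. Gu\'eritaud and Kassel \cite[\S 10]{GK} observed that a best Lipschitz constant smaller than $1$ can exceed the ratio of the length spectra. Scott's right-angled polygons \cite{Sc} let us produce this gap inside a prescribed cocompact Fuchsian group. Deraux \cite{De} gave holomorphic retractions of ball quotients onto geodesic curves. The link between them is that complex geodesics and real planes in complex hyperbolic space differ in scale by a factor $2$, so a gap around $1/2$ becomes a gap around $1$.

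Two questions are left open. We prove uniqueness of the maximal graph only when $M$ or $Y$ has dimension at most $2$, and we have no counterexample for $SU(n,1)$ with $n\geq4$.

\section{Group manifolds and geometric fibrations}\label{sec:group}

Let $G$ be $SO_0(n,1)$ or $SU(n,1)$, with $n\geq2$. Let $X$ be its symmetric space and $K$ the stabilizer of a point $x_0\in X$. The group $G\times G$ acts on $G$ by $(g_1,g_2)\cdot g=g_2gg_1^{-1}$. The translates of $K$ are the sets
$$L_{x,y}=\{g\in G\mid gx=y\},\qquad (x,y)\in X\times X,$$
and $(g_1,g_2)\cdot L_{x,y}=L_{g_1x,g_2y}$. Since $G$ is transitive on pairs of points at a given distance,
\begin{equation}\label{eq:meet}
L_{x,y}\cap L_{x',y'}\neq\emptyset\iff d(x,x')=d(y,y').
\end{equation}
We give the space of translates $X\times X$ the metric $g_X\oplus(-g_X)$. For $G=SO_0(2,1)$ the translates are the time-like geodesics of AdS space, and $X\times X$ is the time-like part of the Klein quadric considered in \cite{AL}.

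Let $\Gamma<G$ be a torsion-free cocompact lattice and $\rho:\Gamma\to G$ a representation. We let $\Gamma$ act on $G$ by $\gamma\cdot g=\rho(\gamma)g\gamma^{-1}$. The next lemma is a well-known case of the criteria of Kobayashi and Benoist \cite{Ko,Be}.

\begin{Lemma}\label{lem:proper}
Suppose that $d(x_0,\rho(\gamma)x_0)\leq\lambda\, d(x_0,\gamma x_0)+C$ for all $\gamma\in\Gamma$, with $0\leq\lambda<1$. Then $\Gamma$ acts freely, properly discontinuously and cocompactly on $G$.
\end{Lemma}
\begin{proof}
The function $|g|=d(x_0,gx_0)$ is proper on $G$. If $g'=\gamma^{-1}\cdot g$, then $|g'|=d(\rho(\gamma)x_0,g\gamma x_0)$. Hence
$$|\gamma|=d(gx_0,g\gamma x_0)\leq|g|+|\rho(\gamma)|+|g'|,$$
and $(1-\lambda)|\gamma|\leq|g|+|g'|+C$. So the action is properly discontinuous, and it is free because $\Gamma$ has no torsion.

Let $\delta$ be the diameter of $X/\Gamma$. Given $g$, choose $\gamma$ with $d(g\gamma x_0,x_0)\leq\delta$. Then $|\gamma|\leq|g|+\delta$ and $|g'|\leq\lambda(|g|+\delta)+C+\delta$. Iterating, we see that every orbit meets a fixed compact set.
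\end{proof}

A \emph{geometric fibration} is a locally trivial bundle $\pi:G\to B$ over a manifold, whose fibers are translates of $K$ and are permuted by $\Gamma$. The conjecture asks for a smooth one whenever the action is properly discontinuous and cocompact. We only require $\pi$ to be continuous. Writing $\pi^{-1}(b)=L_{x_b,y_b}$, we call $b\mapsto(x_b,y_b)$ the \emph{Gauss map}.

Gu\'eritaud and Kassel \cite{GK} construct geometric fibrations as follows. Let $f:X\to X$ be smooth and $\rho$-equivariant, with Lipschitz constant less than $1$. Let $\pi(g)$ be the unique fixed point of $g^{-1}\circ f$. The map $\pi:G\to X$ is equivariant, it is smooth by the implicit function theorem, and its fibers are the sets $L_{x,f(x)}$. If $s$ is a smooth section of $G\to X$, $g\mapsto gx_0$, then $(x,k)\mapsto s(f(x))\,k\,s(x)^{-1}$ trivializes $\pi$. Thus $\pi$ is a smooth geometric fibration, and its Gauss map is the graph of $f$.

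We will need a converse.

\begin{Proposition}\label{prop:graph}
Suppose that $d(x_0,\gamma x_0)-d(x_0,\rho(\gamma)x_0)$ is not bounded above on $\Gamma$. If there is a geometric fibration, then there is a $\rho$-equivariant $1$-Lipschitz map $X\to X$.
\end{Proposition}
\begin{proof}
The fiber $L_b=\pi^{-1}(b)$ depends continuously on $b$ in the Hausdorff topology. So does $L_b^{-1}L_b$, which is the stabilizer of $x_b$. The orbit of $x_{b_0}$ under this stabilizer is a sphere of diameter $2d(x_b,x_{b_0})$, and it shrinks to a point as $b\to b_0$. Hence $x_b$ is continuous in $b$. Applying a local section of $\pi$ to $x_b$, we see that $y_b$ is continuous too.

The manifold $B$ is connected and $\dim B=\dim X\geq2$, so the complement of the diagonal in $B\times B$ is connected. By \eqref{eq:meet}, the function $d(x_b,x_{b'})-d(y_b,y_{b'})$ has no zero on this complement. By hypothesis it is positive at some pair $(b,\gamma b)$. Therefore
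\begin{equation}\label{eq:contract}
d(y_b,y_{b'})<d(x_b,x_{b'})\qquad\text{for all } b\neq b'.
\end{equation}
In particular $b\mapsto x_b$ is injective, and its image is open by invariance of domain.

The image is also closed. Indeed, if $x_{b_k}\to x$, then $y_{b_k}$ is bounded by \eqref{eq:contract}. So elements $g_k\in L_{b_k}$ subconverge to some $g$, and $x=x_{\pi(g)}$. Thus $b\mapsto x_b$ is a bijection onto $X$, and $x_b\mapsto y_b$ is the required map.
\end{proof}

\section{Spacelike graphs and domination conditions}\label{sec:domination}

In sections \ref{sec:domination}--\ref{sec:construction} the setting is more general. Let $M$ be a closed connected Riemannian manifold of dimension $n\geq2$ and sectional curvature $\geq-1$. Let $(X,g_X)$ be its universal cover and $\Gamma=\pi_1(M)$. Let $(Y,g_Y)$ be a complete simply connected manifold of dimension $m\geq1$ and sectional curvature $\leq-1$, the case $Y=\R$ being allowed. Let $\rho:\Gamma\to\mathrm{Isom}(Y)$ be a representation. We give $X\times Y$ the metric $\langle\cdot,\cdot\rangle=g_X\oplus(-g_Y)$.

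A smooth equivariant map $f:X\to Y$ is \emph{spacelike} if the tensor $h=g_X-f^*g_Y$ induced on its graph is positive definite. As $M$ is compact, this means that $f$ has Lipschitz constant less than $1$. We then write $\Vol(f)$ for the volume of $(M,h)$. A spacelike map is \emph{maximal} if its graph has zero mean curvature. Equivalently, it is a critical point of $\Vol$. Such submanifolds are called minimal in \cite{AL}.

Fix $x_0\in X$ and $y_0\in Y$. We say that $\rho$ is
\begin{itemize}
\item \emph{strictly dominated} if some equivariant map $X\to Y$ has Lipschitz constant less than $1$;
\item \emph{coarsely dominated} if $d(x_0,\gamma x_0)-d(y_0,\rho(\gamma)y_0)\to+\infty$ as $\gamma$ leaves every finite subset of $\Gamma$;
\item \emph{reductive} if it fixes no point of $\partial_\infty Y$, or preserves a geodesic.
\end{itemize}
Strict domination clearly implies coarse domination.

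Suppose that $\rho$ preserves a geodesic $\ell$. The projection $Y\to\ell$ is smooth, equivariant and $1$-Lipschitz, so composing with it does not decrease $\Vol$. Moreover $X\times\ell$ is totally geodesic. To construct maximal maps, or maps of largest volume, we may therefore replace $Y$ by $\ell$. So for reductive representations we may assume:
\begin{equation}\tag{$*$}
\rho\text{ fixes no point of }\partial_\infty Y,\quad\text{or}\quad Y=\R\text{ and }\rho\text{ acts by translations.}
\end{equation}

\begin{Lemma}\label{lem:C0}
Assume $(*)$ and fix $\Lambda\geq1$. There is a compact subset of $Y$ containing $f(x_0)$ for every equivariant $\Lambda$-Lipschitz map $f$, after composing $f$ with a translation in the second case of $(*)$. If $\rho$ is coarsely dominated, there is also $D>0$ such that all these maps satisfy
\begin{equation}\label{eq:D}
d(x,x')\geq D\ \Longrightarrow\ \cosh d(f(x),f(x'))\leq\tfrac14\cosh d(x,x').
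\end{equation}
\end{Lemma}
\begin{proof}
We have $d(f(x_0),\rho(\gamma)f(x_0))\leq\Lambda\,d(x_0,\gamma x_0)$. So any limit in $\partial_\infty Y$ of points $f_k(x_0)$ is fixed by $\rho$. This gives the first claim, which is trivial for translations.

By this claim and the compactness of $M$, there is a constant $C$, independent of $f$, such that for all $x,x'$ some $\gamma$ satisfies
$$|d(x,x')-d(x_0,\gamma x_0)|\leq C,\qquad d(f(x),f(x'))\leq d(y_0,\rho(\gamma)y_0)+C.$$
By coarse domination, $d(x,x')-d(f(x),f(x'))\geq\log8$ as soon as $d(x,x')$ is large enough. This implies \eqref{eq:D}.
\end{proof}

\section{The pullback metrics along the mean curvature flow}\label{sec:estimate}

Let $F=(u,v):X\to X\times Y$ be an equivariant spacelike immersion, with induced metric $h=u^*g_X-v^*g_Y$. The map $u$ is a local diffeomorphism which descends to $M$. Hence it is a covering of $X$, and so a diffeomorphism. The image of $F$ is thus the graph of the spacelike map $f=v\circ u^{-1}$.

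Below, $\nabla$, $\Delta$ and $\Ric$ refer to $h$. The second fundamental form of $F$ is $A=(\nabla du,\nabla dv)$, and the mean curvature is $H=\tr A$. For a normal vector $\nu$ we put $\|\nu\|^2=-\langle\nu,\nu\rangle\geq0$.

At a given point, choose an $h$-orthonormal basis $e_1,\dots,e_n$ that diagonalizes $v^*g_Y$, with eigenvalues $s_1^2\geq\dots\geq s_n^2$. It also diagonalizes $u^*g_X$, with eigenvalues $c_i^2=1+s_i^2$. The operator norm of $df$ is $s_1/c_1$, so we need an upper bound for $c_1$. A normal vector $\nu=(\nu_X,\nu_Y)$ satisfies $\nu_X=df^*\nu_Y$. Hence $c_1^2|\nu_X|^2\leq s_1^2|\nu_Y|^2$, that is,
\begin{equation}\label{eq:normal}
|\nu_X|^2\leq s_1^2\|\nu\|^2.
\end{equation}

By a \emph{flow} we mean a smooth family $F_t$, $0\leq t<t_{\max}$, of such immersions with $\partial_tF=H$. Equivalently, $\partial_tu=\tr\nabla du$ and $\partial_tv=\tr\nabla dv$. A maximal map gives a stationary flow.

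\begin{Lemma}\label{lem:bochner}
Near any point $(p,t)$ of a flow there is a smooth function $\eta\leq\log c_1^2$ such that, at $(p,t)$,
$$\eta=\log c_1^2\qquad\text{and}\qquad(\partial_t-\Delta)\eta\leq2(n-1)s_1^2.$$
\end{Lemma}
\begin{proof}
Extend $e_1$ to a time-independent vector field $w$ by parallel transport along the $h_t$-geodesics from $p$. Then $\nabla w=0$ and $\Delta w=0$ at $(p,t)$. Put $q=|du(w)|^2/h(w,w)$ and $\eta=\log q$. We have $q\leq c_1^2$, with equality at $(p,t)$. All the computations below are at that point.

Put $R^X_k=g_X(R^X(du\,e_1,du\,e_k)du\,e_k,du\,e_1)$, and define $R^Y_k$ in the same way from $v$. Both vanish for $k=1$. For $k\geq2$ the curvature assumptions give
\begin{equation}\label{eq:curv}
R^X_k\geq-c_1^2c_k^2,\qquad R^Y_k\leq-s_1^2s_k^2.
\end{equation}
The Gauss equation and the identity $\partial_th=-2\langle H,A\rangle$ give
$$(2\Ric+\partial_th)(e_1,e_1)=2\sum_k(R^X_k-R^Y_k)+2\sum_k\|A(e_1,e_k)\|^2.$$
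Since $\partial_tu=\tr\nabla du$, the Bochner formula reads
$$\big((\nabla_t-\Delta)du\big)(e_1)=-du(\Ric e_1)+\sum_kR^X(du\,e_1,du\,e_k)du\,e_k.$$
Let $N=\sum_k|\nabla du(e_1,e_k)|^2$. As $e_1$ is an eigenvector of $u^*g_X$, we obtain
\begin{align*}
(\partial_t-\Delta)q&=-c_1^2(2\Ric+\partial_th)(e_1,e_1)+2\sum_kR^X_k-2N\\
&=\sum_k\big(2c_1^2R^Y_k-2s_1^2R^X_k\big)-2c_1^2\sum_k\|A(e_1,e_k)\|^2-2N\\
&\leq2(n-1)s_1^2c_1^2-4N.
\end{align*}
The last line uses \eqref{eq:curv}, the identity $c_k^2-s_k^2=1$, and \eqref{eq:normal} applied to $\nu=A(e_1,e_k)$.

Finally $dq(e_k)=2g_X(\nabla du(e_1,e_k),du\,e_1)$, so $|\nabla q|^2\leq4c_1^2N$. The lemma follows from $(\partial_t-\Delta)\eta=q^{-1}(\partial_t-\Delta)q+q^{-2}|\nabla q|^2$.
\end{proof}

By itself, this inequality allows $c_1$ to blow up in finite time. Condition \eqref{eq:D} prevents this.

\begin{Theorem}\label{thm:gradient}
Consider a flow such that all the maps $f_t$ satisfy \eqref{eq:D} with the same $D$, and put $E=\cosh D$. Then, everywhere and at all times,
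$$c_1^2\leq e^{3nE}\max\Big\{1+2n^2E,\ \sup_{t=0}c_1^2\Big\}.$$
A maximal map satisfying \eqref{eq:D} has $c_1^2\leq e^{3nE}(1+2n^2E)$.
\end{Theorem}
\begin{proof}
For $p,p'\in X$ put
$$a=\cosh d(u_t(p),u_t(p')),\qquad b=\cosh d(v_t(p),v_t(p')),\qquad\psi=b-\tfrac14a.$$
We have $b\leq a$, and $\psi=\frac34$ when $p=p'$. By \eqref{eq:D}, $\psi>0$ implies $a\leq E$. In particular $\psi\leq\frac34E$ everywhere. Fix $0<t_1<t_{\max}$, and consider on $X\times X\times[0,t_1]$ the $\Gamma$-invariant function
$$Z(p,p',t)=\log c_1^2(p,t)+4n\,\psi(p,p',t).$$
Where $\psi<\frac34$ we have $Z(p,p',t)<Z(p,p,t)$. The set $\{\psi\geq\frac34\}$ is compact modulo $\Gamma$. So $Z$ attains its maximum at some point $(p,p',t)$ of this set. It suffices to show that $s_1^2(p,t)\leq2n^2E$ if $t>0$. For a stationary flow we can always take $t>0$, which gives the last assertion.

Let $\mathcal L=\partial_t-\Delta_p-\Delta_{p'}$ and $S=|dv|^2(p)+|dv|^2(p')$, where $|dv|^2=\sum s_i^2$. Apply $\mathcal L$ to a smooth function of $(v(p),v(p'))$. The first order terms cancel by the flow equation, and only the Hessians in each separate variable remain. The same holds for $u$.

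On $Y\times Y$ the function $\cosh d$ is smooth. By Hessian comparison, its Hessian in each variable is at least $(\cosh d)\,g_Y$. Hence
$$\mathcal Lb\leq-Sb.$$

On $X$ we must avoid the cut locus. Let $d_0$ be the distance from $u_t(p)$ to $u_t(p')$. If $d_0>0$, let $z$ be the midpoint of a minimizing geodesic between them, and replace $\cosh d(x,x')$ by $\cosh(d(x,z)+d(z,x'))$. This function is smooth near our pair of points. At this pair, its Hessian in each variable is at most
$$\max\{\cosh d_0,\ \sinh d_0\coth(d_0/2)\}\,g_X=(a+1)\,g_X.$$
If $d_0=0$, the function $\cosh d$ itself has these properties. We obtain a smooth function $\tilde a\geq a$ near $(p,p',t)$ such that, at that point,
$$\tilde a=a,\qquad\mathcal L\tilde a\geq-(a+1)(S+2n).$$
Since $\psi\geq\frac34$ and $a\leq E$ there,
$$\mathcal L\big(b-\tfrac14\tilde a\big)\leq-S\big(\psi-\tfrac14\big)+\tfrac n2(a+1)\leq-\tfrac12s_1^2(p,t)+nE.$$

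Let $\eta$ be given by Lemma \ref{lem:bochner}. The smooth function $\eta+4n(b-\frac14\tilde a)$ is at most $Z$ and equals $Z$ at $(p,p',t)$. So it has a local maximum there, and
$$0\leq\mathcal L\big(\eta+4n(b-\tfrac14\tilde a)\big)\leq2(n-1)s_1^2-2ns_1^2+4n^2E.$$
Thus $s_1^2\leq2n^2E$.
\end{proof}

\section{Construction of maximal graphs}\label{sec:construction}

\begin{Theorem}\label{thm:main}
Let $M$ be a closed connected Riemannian manifold of sectional curvature $\geq-1$, let $Y$ be a Hadamard manifold of sectional curvature $\leq-1$, and let $\rho:\pi_1(M)\to\mathrm{Isom}(Y)$ be a representation. The following are equivalent:
\begin{enumerate}
\item $\rho$ is reductive and coarsely dominated;
\item $\rho$ is reductive and strictly dominated;
\item there is a $\rho$-equivariant maximal map $\widetilde M\to Y$.
\end{enumerate}
When they hold, some maximal map has the largest volume among all equivariant spacelike maps.
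\end{Theorem}

For hyperbolic $M$, the equivalence of (1) and (2) is due to Gu\'eritaud and Kassel \cite{GK}; see the introduction of \cite{T1} for targets of variable curvature. We do not use their result. We begin with the higher order estimates, which are standard once $c_1$ is bounded.

\begin{Lemma}\label{lem:higher}
Assume $(*)$, and consider a flow with $c_1\leq C_0$. Then each $\|\nabla^kA\|$ is bounded uniformly in time. For stationary flows the bound depends only on $k$, $C_0$, $M$, $Y$ and $\rho$.
\end{Lemma}
\begin{proof}
By Lemma \ref{lem:C0}, the graphs stay in a fixed compact subset of $(X\times Y)/\Gamma$, up to translations when $Y=\R$. By the bound on $c_1$ and \eqref{eq:normal}, their orthonormal tangent and normal frames also stay in a compact set. So the ambient curvature and all its derivatives have bounded components in these frames.

We use the evolution equation of $\|A\|^2$ for a spacelike flow with negative definite normal bundle \cite[\S\S 2 and 4]{LS}. Write $A^1,\dots,A^m$ for the components of $A$ in an orthonormal normal frame. The equation is
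$$(\partial_t-\Delta)\|A\|^2=-2\|\nabla A\|^2-2\sum_{\alpha,\beta}\Big((\tr A^\alpha A^\beta)^2+\big|[A^\alpha,A^\beta]\big|^2\Big)+\mathcal R,$$
where $\mathcal R$ consists of contractions of the ambient curvature with $A\otimes A$, and of its derivative with $A$. Hence
$$(\partial_t-\Delta)\|A\|^2\leq-2\|\nabla A\|^2-\tfrac2m\|A\|^4+C(1+\|A\|^2),$$
and the maximum principle bounds $\|A\|$.

Suppose that $A,\dots,\nabla^{k-1}A$ are bounded. Differentiating the evolution equation of $A$ gives, as usual,
$$(\partial_t-\Delta)\|\nabla^kA\|^2\leq-2\|\nabla^{k+1}A\|^2+C_k(1+\|\nabla^kA\|^2).$$
So $\Theta=\|\nabla^kA\|^2+(C_k+1)\|\nabla^{k-1}A\|^2$ satisfies $(\partial_t-\Delta)\Theta\leq-\Theta+C_k'$, and is bounded. In the stationary case, we evaluate these inequalities at a maximum point on $M$, and no initial data enter.
\end{proof}

Note that $A$ is the normal part of $(0,\nabla df)$. So a family of equivariant maps with uniform bounds on $f(x_0)$, on $c_1$ and on every $\nabla^kA$ is precompact in the smooth topology, and its limits are spacelike.

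\begin{proof}[Proof of Theorem \ref{thm:main}]
We know that (2) implies (1).

Assume (3), and let $f$ be maximal. Then $\rho$ is strictly dominated. Suppose that $\rho$ fixes $\xi\in\partial_\infty Y$. A Busemann function $\beta$ at $\xi$ is $C^2$, with Hessian at least $g_Y-d\beta^2$ \cite{HI}. The form $d(\beta\circ f)$ descends to $M$, and $f$ is harmonic for $h$. Therefore
$$0=\int_M\Delta(\beta\circ f)\geq\int_M\big(|df|^2-|d(\beta\circ f)|^2\big).$$
The last integrand is non-negative, so it vanishes and $df$ takes values in $\R\nabla\beta$. The image of $f$ then lies in a single geodesic ending at $\xi$, and this geodesic is invariant. This proves (2).

Now assume (1). As explained in section \ref{sec:domination}, we may assume $(*)$.

\emph{Step 1: for every spacelike $f_0$ there is a maximal $f$ with $\Vol(f)\geq\Vol(f_0)$.} Up to reparametrization, the flow of a graph is the system $\partial_tf=\tr_h\nabla^{g_X}df$. This system is quasilinear and strictly parabolic, so the flow starting at the graph of $f_0$ exists for a short time. By Lemma \ref{lem:C0} with $\Lambda=1$ and Theorem \ref{thm:gradient}, $c_1$ is bounded uniformly in time. By Lemma \ref{lem:higher}, so are all the $\nabla^kA$. Hence the flow exists for all time. We have
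$$\frac d{dt}\Vol(f_t)=\int_M\|H\|^2,\qquad\Vol(f_t)\leq\Vol(M,g_X).$$
So $\int_M\|H\|^2\to0$ along some sequence of times. After translations if $Y=\R$, a subsequence of the corresponding maps converges smoothly to the required $f$.

\emph{Step 2: a spacelike map exists.} Smooth equivariant maps exist because $Y$ is contractible. Let $\lambda_0$ be the infimum of their Lipschitz constants, and suppose that $\lambda_0\geq1$. Let $D$ be given by Lemma \ref{lem:C0} for $\Lambda=\lambda_0+1$.

For $\lambda\in(\lambda_0,\Lambda]$, consider the metric $\lambda^2g_X$. Its curvature is still $\geq-1$, the representation is still coarsely dominated, and there is now a spacelike map. Step 1 gives a map $f_\lambda$ which is maximal for $\lambda^2g_X$. This map is $\Lambda$-Lipschitz for $g_X$, so it satisfies \eqref{eq:D} for $g_X$. Hence it satisfies \eqref{eq:D} for $\lambda^2g_X$, with the constant $\Lambda D$.

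By the last assertion of Theorem \ref{thm:gradient}, $f_\lambda$ is $(1-\varepsilon)$-Lipschitz for $\lambda^2g_X$, where $\varepsilon>0$ depends only on $n$ and $\Lambda D$. Thus $\lambda_0\leq(1-\varepsilon)\lambda$. Letting $\lambda\to\lambda_0$ gives a contradiction. Together with Step 1, this proves (3).

\emph{Step 3: the largest volume is attained.} By Step 1, the supremum of $\Vol$ is approached by maximal maps. By Lemma \ref{lem:C0}, Theorem \ref{thm:gradient} and Lemma \ref{lem:higher}, the set of maximal maps is compact in the smooth topology, up to translations when $Y=\R$.
\end{proof}

When $M$ is a hyperbolic surface, the following uniqueness statement is contained in \cite{T1}.

\begin{Proposition}
Suppose that $\min(n,m)\leq2$. Then two equivariant maximal maps either coincide, or take values in one geodesic and differ by a translation along it.
\end{Proposition}
\begin{proof}
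Let $f_r$, $0\leq r\leq1$, be the geodesic homotopy between them. Put $V=\partial_rf_r$ and $h_r=g_X-f_r^*g_Y$. For a tangent vector $w$, the field $J=df_r(w)$ is a Jacobi field, so
$$h_r'(w,w)=-2g_Y(\nabla_wV,J),\qquad h_r''(w,w)\leq-2|\nabla_wV|^2-2|J\wedge V|^2.$$
By concavity, every $h_r$ is positive definite. Its volume density $\mu$ satisfies
$$\mu''/\mu=\tfrac12\tr h_r''-\tfrac12|h_r'|^2+\tfrac14(\tr h_r')^2.$$
The quadratic form $h_r'$ vanishes on $\ker df_r$, which has codimension at most $2$. Hence $(\tr h_r')^2\leq2|h_r'|^2$, and $\mu''/\mu\leq\frac12\tr h_r''\leq0$.

So $\Vol(f_r)$ is concave, with zero derivative at both ends. This forces $h_r''=0$. Then $V$ is parallel along $f_0$ and $df_0\wedge V=0$. If $V\neq0$, it follows that $f_0$ takes values in the geodesic tangent to $V$, and that $f_1$ is its translate by $|V|$.
\end{proof}

\section{Maximal immersions and fibers of the quotients of $SO_0(n,1)$}

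We now take $X=Y=\HH^n$, so that $X\times Y$ is the space of translates of $SO(n)$ in $G=SO_0(n,1)$. For $n=2$, the next theorem is the characterization given by Alessandrini and Li.

\begin{Theorem}\label{thm:SO}
Let $\Sigma$ be a closed connected $n$-manifold, $n\geq2$, and let $j,\rho:\pi_1(\Sigma)\to SO_0(n,1)$ be representations. There is a $(j,\rho)$-equivariant spacelike maximal immersion $\widetilde\Sigma\to\HH^n\times\HH^n$ if and only if $j$ is the holonomy of a hyperbolic structure on $\Sigma$ for which $\rho$ is strictly dominated, and $\rho$ is reductive.

In this case $(j,\rho)$ acts freely, properly discontinuously and cocompactly on $SO_0(n,1)$. Every such immersion is an embedding, and it is the Gauss map of a smooth geometric fibration.
\end{Theorem}
\begin{proof}
The ``if'' part is Theorem \ref{thm:main}. Conversely, let $(u,v)$ be such an immersion. Then $u^*g_X$ is positive definite, so it descends to a hyperbolic metric on $\Sigma$ with developing map $u$ and holonomy $j$. As $\Sigma$ is closed, $u$ is a diffeomorphism. The immersion therefore parametrizes the graph of the maximal map $v\circ u^{-1}$. By Theorem \ref{thm:main}, $\rho$ is reductive and strictly dominated. The remaining claims follow from Lemma \ref{lem:proper} and the construction that follows it.
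\end{proof}

This applies to all compact quotients with reductive holonomy. Indeed, by \cite{Ka} and \cite{Ko}, a torsion-free discrete subgroup of $G\times G$ acting properly discontinuously and cocompactly on $G$ is, after possibly switching the factors, the graph of a coarsely dominated representation $\rho$ of a cocompact lattice. If $\rho$ is reductive, Theorem \ref{thm:main} gives the quotient a geometric fibration with maximal Gauss map.

\section{Reflection groups and Lipschitz constants}\label{sec:reflection}

Let $\HH$ be the hyperbolic plane of curvature $-1$. Tile it by regular right-angled octagons, one of them centered at $o$. The edges of the tiling extend to complete geodesics, which we call \emph{walls}. An octagon is the union of eight equilateral triangles with angles $\pi/4$. The rotations of order $4$ about the vertices of one such triangle generate the $(4,4,4)$ triangle group $T$. It has finite index in the symmetry group of the tiling.

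We construct representations of a subgroup of $T$ which contract orbits by more than any equivariant map can contract $\HH$. As recalled in the introduction, this phenomenon was found in \cite[\S 10]{GK}.

\begin{Proposition}\label{prop:fuchsian}
Let $0<\lambda<1$. There are a finite index subgroup $T_0<T$, positive numbers $\kappa,R,r_1$ with $\kappa<\lambda<r_1/R$, and a continuous family of representations $\tau_r:T_0\to SO_0(2,1)$, $0\leq r\leq r_1$, with $\tau_0$ trivial, such that:
\begin{enumerate}
\item $d(o,\tau_r(w)o)\leq\kappa\,d(o,wo)+2r$ for all $w\in T_0$;
\item every map $\HH\to\HH$ that is $\tau_r$-equivariant under a finite index subgroup of $T_0$ has Lipschitz constant at least $r/R$;
\item $\tau_r$ is the composition of a homomorphism from $T_0$ to the free group $F_2$, with image of finite index, and a representation of $F_2$. For $r>0$ the latter sends the two generators to translations along distinct intersecting geodesics.
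\end{enumerate}
\end{Proposition}
\begin{proof}
\emph{Three walls and three points.} Choose a wall $\ell_1$ at a large distance $R$ from $o$. Let $\ell_2,\ell_3$ be its images under the rotations of angle $\pm3\pi/4$ about $o$; these are also walls. Let $p_i\in\ell_i$ be the point closest to $o$. Let $q_i$ be the point at distance $r$ from $o$ on the ray through $p_i$. The angles $\alpha_{ij}$ between these rays are $3\pi/4$, $3\pi/4$ and $\pi/2$.

For $R$ large the three walls are disjoint. For $i\neq j$, the distances $d_{ij}=d(\ell_i,\ell_j)$ and $\delta_{ij}(r)=d(q_i,q_j)$ are given by
$$\cosh\frac{d_{ij}}2=\cosh R\,\sin\frac{\alpha_{ij}}2,\qquad\sinh\frac{\delta_{ij}(r)}2=\sinh r\,\sin\frac{\alpha_{ij}}2.$$
As $R\to\infty$, it follows that
$$\lambda\,d_{ij}-\delta_{ij}(\lambda R)\longrightarrow-2(1-\lambda)\log\sin\frac{\alpha_{ij}}2>0.$$
Fix $\ell_1$ so far away that these three differences are positive. As $\delta_{ij}$ is continuous and increasing, there are $r_1>\lambda R$ and $\kappa<\lambda$ such that
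\begin{equation}\label{eq:kappa}
\delta_{ij}(r)\leq\kappa\,d_{ij}\qquad\text{for }0\leq r\leq r_1.
\end{equation}
This also holds for $i=j$, where both distances are $0$.

\emph{The group.} Let $\Pi$ be the intersection of all the closed half-planes that contain $o$ and are bounded by a wall at distance $\geq R$ from $o$. A ray from $o$ crosses infinitely many walls, and only finitely many walls are at distance $<R$. So the closed convex set $\Pi$ contains no ray from $o$, and it is compact. Walls that meet are orthogonal, so $\Pi$ is a right-angled polygon. It contains the closed ball of radius $R$ about $o$, and $\ell_i$ is the only geodesic through $p_i$ at distance $\geq R$ from $o$. Hence each $\ell_i$ contains a side of $\Pi$.

Let $W$ be the group generated by the reflections in the sides of $\Pi$, and let $\sigma_i\in W$ be the reflection in $\ell_i$. By Poincar\'e's theorem, $\Pi$ is a fundamental domain for $W$. So $W$ has finite index in the symmetry group of the tiling. The defining relations of $W$ say that the generators are involutions and that reflections in adjacent sides commute. Since the $\ell_i$ are disjoint, killing all the other generators defines a surjection
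$$W\longrightarrow\langle\sigma_1\rangle*\langle\sigma_2\rangle*\langle\sigma_3\rangle=\Z/2*\Z/2*\Z/2.$$
Define $\tau_r$ on $W$ by composing this surjection with $\sigma_i\mapsto\iota_i$, where $\iota_i$ is the rotation of angle $\pi$ about $q_i$.

The words of even length in the free product form a free group $F_2$ on $\sigma_1\sigma_2$ and $\sigma_1\sigma_3$. Let $T_0$ be the intersection of $T$ with the preimage of $F_2$ in $W$. For $r=0$ the three rotations coincide, so $\tau_0$ is trivial on $T_0$. For $r>0$ the points $q_i$ are not collinear, and $\iota_1\iota_j$ is a translation along the geodesic through $q_1$ and $q_j$. This proves (3).

\emph{Proof of (1).} Let $w\in W$ and $\varepsilon>0$. Join $o$ to $wo$ by a path of length at most $d(o,wo)+\varepsilon$, in general position with respect to the translates of $\Pi$. It crosses tiles $\Pi,\ t_1\Pi,\ \dots,\ t_1\cdots t_N\Pi$, where the $t_j$ are generators and $w=t_1\cdots t_N$. Folding the path into $\Pi$ gives a path of the same length, which visits the sides corresponding to $t_1,\dots,t_N$ in this order.

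Let $\sigma_{i_1},\dots,\sigma_{i_k}$ be the letters of this word that lie in $\{\sigma_1,\sigma_2,\sigma_3\}$. If $k=0$ then $\tau_r(w)=1$. Otherwise,
$$\sum_{j<k}d_{i_ji_{j+1}}\leq d(o,wo)+\varepsilon,\qquad\tau_r(w)=\iota_{i_1}\cdots\iota_{i_k}.$$
Put $z_j=\iota_{i_1}\cdots\iota_{i_{j-1}}q_{i_j}=\iota_{i_1}\cdots\iota_{i_j}q_{i_j}$. Then
$$d(o,z_1)=d(z_k,\tau_r(w)o)=r,\qquad d(z_j,z_{j+1})=\delta_{i_ji_{j+1}}(r).$$
The triangle inequality and \eqref{eq:kappa} give (1), on letting $\varepsilon\to0$.

\emph{Proof of (2).} Let $f$ be $L$-Lipschitz and equivariant under a finite index subgroup $W'<W$. The map $\tau_r(w)\circ f\circ w^{-1}$ depends only on the coset $wW'$. As in \cite{GK}, let $\bar f$ be the pointwise barycenter of these finitely many maps. It is $W$-equivariant. It is also $L$-Lipschitz, because in a Hadamard manifold the distance between the barycenters of two tuples is at most the average distance between corresponding points \cite{Stu}.

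Since $\sigma_i$ fixes $p_i$, and $q_i$ is the only fixed point of $\iota_i$, we have $\bar f(p_i)=q_i$. Hence $d(\bar f(o),q_i)\leq LR$ for $i=1,2,3$. The three rays do not lie in an open half-plane, so every direction at $o$ makes an angle $\geq\pi/2$ with one of them. Thus every point of $\HH$ is at distance at least $r$ from some $q_i$. We conclude that $r\leq LR$.
\end{proof}

This shows that the curvature bound in Theorem \ref{thm:main} is sharp. Let $M$ be the quotient of $\HH$ by a torsion-free finite index subgroup of $T_0$. Let $Y$ be $\HH$ with distances divided by $\lambda$, so that its curvature is $-\lambda^2$. Then $\tau_{r_1}$ is reductive by (3) and coarsely dominated by (1). By (2), it admits no equivariant $1$-Lipschitz map.

\section{Properly discontinuous actions without geometric fibrations}

In this section $X$ is the complex hyperbolic space of complex dimension $n$, with holomorphic sectional curvature $-1$. Complex geodesics have curvature $-1$, while totally geodesic real planes have curvature $-1/4$. We use the following known result.

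\begin{Theorem}[Deligne--Mostow \cite{DM}, Deraux \cite{De}]\label{thm:deraux}
For $n=2,3$ there are a cocompact lattice $\Gamma_n<PU(n,1)$, a complex geodesic $\HH\subset X$ whose stabilizer in $\Gamma_n$ acts on it as $T$, a homomorphism $\varphi:\Gamma_n\to T$, and a $\varphi$-equivariant holomorphic map $\Phi:X\to\HH$ which is the identity on $\HH$.
\end{Theorem}

We indicate how this statement is read from \cite{De}; see also \cite[\S 5]{Sto}. The orbifold $X/\Gamma_3$ is the moduli space of stable configurations $(z_1,\dots,z_6)$ on the projective line, with weights $(3,3,3,3,3,1)/8$. It is compact because no subset of the weights has sum $1$. By \cite[Theorem 3.1(v)]{De}, forgetting $z_5$ and $z_6$ is a holomorphic map of orbifolds onto the moduli space with weights $(3,3,3,7)/8$. The latter is a sphere with three cone points of order $(1-6/8)^{-1}=4$, so it is $\HH/T$.

By \cite[Proposition 2.8]{De}, the locus $z_4=z_5=z_6$ is a totally geodesic copy of this same orbifold. The forgetful map is the identity on it, and $\Phi$ is a suitable lift of the forgetful map. Note that equivariance gives
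\begin{equation}\label{eq:stab}
\varphi(\gamma)=\gamma|_{\HH}\qquad\text{whenever }\gamma\HH=\HH.
\end{equation}
For $n=2$, restrict $\Phi$ to a $2$-ball that contains $\HH$ and lies over the totally geodesic divisor $z_5=z_6$. The stabilizer of this ball acts on it cocompactly, and $\varphi$ kills the kernel of that action by \eqref{eq:stab}.

\begin{Theorem}\label{thm:SU}
Let $G=SU(2,1)$ or $SU(3,1)$. There are a torsion-free cocompact lattice $\Gamma<G$ and a non-empty open set $\mathcal U\subset\mathrm{Hom}(\Gamma,G)$ such that, for every $\rho\in\mathcal U$:
\begin{enumerate}
\item the action $\gamma\cdot g=\rho(\gamma)g\gamma^{-1}$ on $G$ is free, properly discontinuous and cocompact;
\item there is no $\rho$-equivariant $1$-Lipschitz map $X\to X$;
\item there is no geometric fibration, even a continuous one.
\end{enumerate}
The set $\mathcal U$ contains Zariski dense representations. It also contains a representation joined to the trivial one by a path along which (1) holds.

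In particular, the geometric fibration conjecture fails for $(G\times G)/\mathrm{Diag}(G)$.
\end{Theorem}
\begin{proof}
Apply Proposition \ref{prop:fuchsian} with $\lambda=1/2$, so that
$$2\kappa<1<2r_1/R.$$
By Selberg's lemma, the preimage of $\varphi^{-1}(T_0)$ in $G$ has a torsion-free subgroup $\Gamma$ of finite index. We still write $\varphi$ for the induced homomorphism $\Gamma\to T_0$.

The standard subgroup $SO_0(2,1)<G$ preserves a real plane $P\subset X$. There is an $SO_0(2,1)$-equivariant bijection $\theta$ from the hyperbolic plane of curvature $-1$ to $P$, which multiplies distances by $2$. Define
$$\rho_r=\tau_r\circ\varphi:\Gamma\longrightarrow SO_0(2,1)<G,\qquad0\leq r\leq r_1.$$
The representation $\rho_0$ is trivial.

\emph{Every $\rho_r$ satisfies (1).} By the Schwarz--Pick lemma, $\Phi$ is $1$-Lipschitz. Since $o\in\HH\subset X$ is fixed by $\Phi$, we get $d(o,\varphi(\gamma)o)\leq d(o,\gamma o)$. With $y_0=\theta(o)$, Proposition \ref{prop:fuchsian}(1) gives
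\begin{equation}\label{eq:uniform}
d(y_0,\rho_r(\gamma)y_0)=2\,d\big(o,\tau_r(\varphi(\gamma))o\big)\leq2\kappa\,d(o,\gamma o)+4r.
\end{equation}
Changing base points only changes the additive constant, so Lemma \ref{lem:proper} applies.

\emph{The representation $\rho_{r_1}$ satisfies (2) and (3).} Let $f:X\to X$ be $\rho_{r_1}$-equivariant and $L$-Lipschitz. The nearest point projection $\mathrm{pr}:X\to P$ is $1$-Lipschitz and commutes with $SO_0(2,1)$. So the map
$$\theta^{-1}\circ\mathrm{pr}\circ f|_{\HH}$$
is $L/2$-Lipschitz. By \eqref{eq:stab}, it is $\tau_{r_1}$-equivariant under $\varphi(\mathrm{Stab}_\Gamma(\HH))$, which has finite index in $T_0$. Proposition \ref{prop:fuchsian}(2) gives $L\geq2r_1/R>1$. This proves (2), and (3) follows from \eqref{eq:uniform} and Proposition \ref{prop:graph}. At this point the conjecture is already disproved.

\emph{The three properties hold near $\rho_{r_1}$.} For a rank one group $G$, small deformations of a properly discontinuous cocompact action on $G$ remain properly discontinuous and cocompact \cite{GGKW}; see also \cite[Theorem 1.9]{KT}. This gives (1).

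Suppose that representations $\rho^k\to\rho_{r_1}$ have equivariant $1$-Lipschitz maps $f_k$. As in Lemma \ref{lem:C0}, any limit of the points $f_k(o)$ in $\partial_\infty X$ is fixed by $\rho_{r_1}$. There is no such fixed point: by Proposition \ref{prop:fuchsian}(3), the image of $\rho_{r_1}$ contains two loxodromic elements with distinct intersecting axes. So the $f_k$ subconverge to a $\rho_{r_1}$-equivariant $1$-Lipschitz map, which is impossible. This gives (2).

Fix $\gamma\neq1$ in $\Gamma$. By \eqref{eq:uniform} and the continuity of translation lengths, $\rho(\gamma)$ has smaller translation length than $\gamma$ for all $\rho$ near $\rho_{r_1}$. The powers of $\gamma$ then show that Proposition \ref{prop:graph} applies to $\rho$. This gives (3).

Let $\mathcal U$ be an open neighborhood of $\rho_{r_1}$ on which (1)--(3) hold. The representation $\rho_{r_1}$ factors through a homomorphism $\Gamma\to F_2$ with image of finite index. Pairs generating a Zariski dense subgroup are dense in $G\times G$, and Zariski density in $G$ passes to finite index subgroups. Perturbing the images of the two generators of $F_2$ therefore gives Zariski dense representations in $\mathcal U$.
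\end{proof}

\end{document}
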